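\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Hd}{\mathcal H^{\delta}}
\newcommand{\Lip}{\operatorname{Lip}}

\title{The Weyl--Berry law for hyperbolic Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the Dirichlet eigenvalues of a plane open set whose boundary is the Julia set of a hyperbolic rational map, of Hausdorff dimension $\delta>1$. Using Dolgopyat-type estimates to work with shrinking frequency windows, we show that Weyl's law has a second term of order $\lambda^{\delta/2}$, proportional to the Hausdorff measure of the boundary, with a power saving in the error. For these sets, this confirms the form of the Weyl--Berry conjecture proposed by Lapidus.
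\end{abstract}

\maketitle

\section{Introduction}

A central problem of spectral geometry is to describe how the boundary of a membrane affects its high frequencies. For smooth boundaries this is well understood. The leading term of Weyl's law records the area, and a second term, established by Ivrii \cite{Iv} under a condition on periodic billiard paths, records the length of the boundary. Much less is known when the boundary is fractal. This paper treats fractal boundaries produced by complex dynamics. Its main tool comes from the theory of periodic orbits, where the estimates of Dolgopyat \cite{Do} have led to very fine counting results.

We first state the problem. Let $\Omega\subset\C$ be a bounded open set of area $|\Omega|$, and let $N_\Omega(\lambda)$ be the number of eigenvalues of its Dirichlet Laplacian that are at most $\lambda$, counted with multiplicity. Berry \cite{Be} conjectured that if $\partial\Omega$ has Hausdorff dimension $\delta\in(1,2)$, then
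\begin{equation}\label{berry}
N_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\lambda-c\,\Hd(\partial\Omega)\,\lambda^{\delta/2}+o(\lambda^{\delta/2}),\qquad\text{as }\lambda\to\infty,
\end{equation}
where $\Hd$ is Hausdorff measure and $c>0$. In this generality the conjecture is false \cite{BC}, and it remains false when Hausdorff measure is replaced by Minkowski content \cite{LP}. What survives is the bound $O(\lambda^{\delta/2})$ for the remainder in Weyl's law, proved by Lapidus \cite{La1} when the upper Minkowski content is finite. Lapidus \cite{La2} then conjectured that a true second term, a constant multiple of $\lambda^{\delta/2}$, does exist when the boundary is exactly or approximately self-similar and is not of lattice type. Julia sets and limit sets of Kleinian groups are the basic approximately self-similar examples.

The two-term formulae for $N_\Omega$ that we know of concern sets built for the purpose. These are disjoint unions of rescaled copies of a fixed domain, connected sets obtained by opening small gaps between such copies \cite{FV,LV}, and domains with systems of cracks \cite{MV}. For snowflakes, asymptotics have been obtained for the heat equation \cite{FLV,vdB}. For filled Julia sets there are numerical experiments \cite{SW}. We know of no two-term formula for the counting function of a Jordan domain whose boundary is everywhere fractal.

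In this paper we prove \eqref{berry} for hyperbolic Julia sets, with a constant $c$ that depends on the map and with a stronger error term.

\begin{theorem}\label{intro}
Let $f$ be a hyperbolic polynomial of degree at least $2$ which has connected Julia set $J$ and is not conjugate to a monomial. Let $\Omega$ be the interior of its filled Julia set and let $\delta$ be the Hausdorff dimension of $J$. Then there exist $c>0$ and $\eta>0$ such that
\[
N_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\lambda-c\,\Hd(J)\,\lambda^{\delta/2}+O(\lambda^{\delta/2-\eta}),\qquad\text{as }\lambda\to\infty.
\]
In particular, this holds for the Jordan domain bounded by the Julia set of $z^2+a$, for every $a\neq0$ inside the main cardioid of the Mandelbrot set.
\end{theorem}

Our method comes from Sharp and Stylianou \cite{SS}, who count periodic orbits whose logarithmic multiplier lies in a shrinking interval. They smooth the interval at its own scale, apply Fourier inversion, absorb the cost of the smoothing in Dolgopyat-type bounds of the kind proved by Oh and Winter \cite{OW}, and finish with an approximation from above and below. This scheme is relevant here because a wave of frequency $k$ sees pieces of $J$ of size $1/k$, and these are enlarged to a fixed size by iterates of $f$. The second term is therefore governed by the distribution of $\log|(f^n)'|$ near $\log k$. The use of renewal equations for problems of this kind goes back to Lalley \cite{Lal} and, for fractal drums, to \cite{LV}. The contour shift that produces the power saving is as in \cite{PS}.

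Two further ingredients are needed. The first is an approximate conformal covariance of the local spectral zeta function (Proposition \ref{cov}), which brings in the transfer operator. The second concerns the approximation step. If the frequency $k$ is smoothed over a window of relative width $\ell$, monotonicity of $N_\Omega$ gives an error $\ell k^2$, which swamps the second term $k^\delta$ for every window that we can handle. Lemma \ref{onesided} reduces this error to $\ell^{\delta-1}k^\delta$.

A version of Theorem \ref{intro} for rational maps and their conformal images is stated in the next section as Theorem \ref{main}. We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$ for some constant $C$. Throughout, $s=\sigma+it$ is a complex variable.

\section{Drums bounded by hyperbolic Julia sets}

Let $f$ be a rational map of degree at least $2$ whose Julia set $J$ does not contain $\infty$. The map is \emph{hyperbolic} if there are $C>0$ and $\gamma>1$ such that $|(f^n)'(z)|\ge C\gamma^n$ for all $z\in J$ and $n\ge1$. In that case the Hausdorff dimension $\delta$ of $J$ is less than $2$ \cite{Su}.

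By a \emph{drum} for $f$ we mean a non-empty bounded set $\Omega\subset\C$ which is a union of Fatou components and satisfies $f^{-1}(\Omega)=\Omega$. An example is the basin of an attracting cycle, in any coordinate in which $\infty$ lies in a different basin. The exterior $\widehat\C\setminus\overline\Omega$ of a drum is also a non-empty, completely invariant union of Fatou components. By Montel's theorem, both sets have boundary $J$.

\begin{theorem}\label{main}
Let $f$ be a hyperbolic rational map with $\delta>1$ and let $\Omega$ be a drum for $f$. There exist $c>0$ and $\eta>0$, depending only on $f$ and $\Omega$, with the following property. For every injective holomorphic map $\Phi$ from a neighbourhood of $\overline\Omega$ into $\C$,
\begin{equation}\label{mainformula}
N_{\Phi(\Omega)}(\lambda)=\frac{|\Phi(\Omega)|}{4\pi}\lambda-c\,\Hd(\Phi(J))\,\lambda^{\delta/2}+O(\lambda^{\delta/2-\eta}),\qquad\text{as }\lambda\to\infty.
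\end{equation}
The implied constant may depend on $\Phi$.
\end{theorem}

Thus Berry's formula holds with a single constant for all conformal images of a given drum. Theorem \ref{intro} is the case where $\Phi$ is the identity. Indeed, under its hypotheses the interior of the filled Julia set is a drum, and $\delta>1$ by a theorem of Zdunik \cite{Zd}. Subtracting two instances of \eqref{mainformula} gives a result for shrinking intervals.

\begin{corollary}
In the setting of Theorem \ref{main}, suppose that $\ell=\ell(\lambda)\to0$ and $\ell\lambda^{\eta}\to\infty$. Then
\[
N_\Omega\big((1+\ell)\lambda\big)-N_\Omega(\lambda)-\frac{|\Omega|}{4\pi}\ell\lambda\;\sim\;-\frac{c\,\delta}{2}\,\Hd(J)\,\ell\lambda^{\delta/2},\qquad\text{as }\lambda\to\infty.
\]
\end{corollary}

Our approximation argument does not use the dynamics, and it also yields the following general statement. For a bounded open set $\Omega$, write $d(x)=d_\Omega(x)$ for the distance from $x$ to $\partial\Omega$ and $0<k_1^2\le k_2^2\le\cdots$ for the Dirichlet eigenvalues. Consider the condition
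\begin{equation}\label{volume}
|\{x\in\Omega: d(x)<r\}|\ll r^{2-\delta}\qquad\text{for all }r>0.
\end{equation}

\begin{theorem}\label{tauber}
Let $\Omega\subset\C$ be any bounded open set satisfying \eqref{volume} for some $\delta\in(1,2)$, and let $A\in\R$. Then
\[
N_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\lambda-(A+o(1))\lambda^{\delta/2}\qquad\text{as }\lambda\to\infty
\]
if and only if
\[
\sum_j e^{-\tau k_j^2}=\frac{|\Omega|}{4\pi\tau}-\big(A\,\Gamma(1+\delta/2)+o(1)\big)\tau^{-\delta/2}\qquad\text{as }\tau\to0^+.
\]
\end{theorem}

\section{Thermodynamic formalism on the Julia set}

In this section $f$ and $\Omega$ are as in Theorem \ref{main}. We collect the geometric facts that we need and then continue the resolvent of the transfer operator past the line $\sigma=\delta$. We fix
\[
\theta=\tfrac13\min\{\delta-1,\,2-\delta\}.
\]

\subsection{Geometry of the Julia set}
We use two standard consequences of hyperbolicity \cite{Su,PU}. First, there is $r_0>0$ such that, for every $z\in J$ and $n\ge1$, all branches of $f^{-n}$ are defined and univalent on the disc $B(z,4r_0)$, with values in $\C$. Second, the restriction $\nu$ of $\Hd$ to $J$ satisfies
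\begin{equation}\label{regular}
r^\delta\ll\nu(B(z,r))\ll r^\delta\qquad\text{for }z\in J,\ 0<r\le1.
\end{equation}
In particular, $J$ is covered by $O(r^{-\delta})$ discs of radius $r\le 1$, so $\Omega$ satisfies \eqref{volume}. It follows that
\begin{equation}\label{integrable}
\int_\Omega d(x)^{\beta-2}\,dx<\infty\qquad\text{for every }\beta>\delta.
\end{equation}

\begin{lemma}\label{discs}
There is $a>0$ such that, for all $z\in J$ and $0<r\le1$, the disc $B(z,r)$ contains a disc of radius $ar$ lying in $\Omega$ and a disc of radius $ar$ lying in $\C\setminus\overline\Omega$.
\end{lemma}

\begin{proof}
Both sets have boundary $J$. By compactness, every disc $B(\zeta,r_0)$ with $\zeta\in J$ therefore contains a disc of some fixed radius in each of them. Given $z$ and $r$, let $n\ge0$ be the least integer with $|(f^n)'(z)|\ge2r_0/r$, so that $|(f^n)'(z)|\ll1/r$. By Koebe's theorems, the branch of $f^{-n}$ sending $f^n(z)$ to $z$ maps $B(f^n(z),r_0)$ into $B(z,r)$. It maps each of the two small discs onto a set containing a disc of radius $\gg r$. The lemma follows from complete invariance.
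\end{proof}

\subsection{Transfer operators}
Let $\Lip(J)$ be the Banach space of complex Lipschitz functions on $J$. The transfer operators
\[
\Lop_sh(z)=\sum_{f(y)=z}|f'(y)|^{-s}h(y)
\]
form an entire family of bounded operators on $\Lip(J)$. Let $P(\sigma)$ be the pressure of $-\sigma\log|f'|$.

\begin{theorem}[Ruelle--Perron--Frobenius theorem and Bowen's formula, \cite{PP,PU}]\label{rpf}
The function $P$ is analytic and strictly decreasing, with $P(\delta)=0$ and $\chi:=-P'(\delta)>0$. Moreover:
\begin{enumerate}
\item $\Lop_s$ has spectral radius at most $e^{P(\sigma)}$ and essential spectral radius less than $e^{P(\sigma)}$;
\item $e^{P(\sigma)}$ is a simple eigenvalue of $\Lop_\sigma$;
\item $\Lop_\delta^*\nu=\nu$, and the spectral projection of $\Lop_\delta$ for the eigenvalue $1$ is $h\mapsto h_0\int h\,d\nu$, for a strictly positive $h_0\in\Lip(J)$.
\end{enumerate}
\end{theorem}

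\subsection{Decay estimates}
Since $\delta>1$, the map $f$ is not conjugate to a monomial. Hence the following results of Oh and Winter apply.

\begin{theorem}[Theorems 1.1 and 2.5, \cite{OW}]\label{ow}
\leavevmode
\begin{enumerate}
\item The number of primitive periodic orbits whose multiplier has modulus less than $T$ is asymptotic to $T^\delta/(\delta\log T)$ as $T\to\infty$.
\item There are $\varepsilon_0>0$ and $\kappa\in(0,1)$ such that
\[
\|\Lop_s^nh\|_{\Lip(J)}\ll|t|^2\kappa^n\|h\|_{C^1(\C)}
\]
for all $n\ge0$, $|\sigma-\delta|\le\varepsilon_0$, $|t|>1$ and $h\in C^1(\C)$.
\end{enumerate}
\end{theorem}

In \cite{OW}, part (2) is stated for the $C^1$ norm on the disjoint union of neighbourhoods $U_j$ of the elements of a Markov partition. On each $U_j$ their operator is the sum over all inverse branches of $f$, and every point of $J$ is the centre of a disc of fixed radius inside some $U_j$. This gives the form above.

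\begin{proposition}\label{resolvent}
There is $\eta_0\in(0,\theta/2)$ with the following property. Let $v\in C^1_c(\C)$ be real valued and put
\[
F_s=\sum_{n\ge0}\Lop_s^n(e^{sv})\in\Lip(J),\qquad\sigma>\delta.
\]
Then $F_s$ extends meromorphically to a neighbourhood of the strip $S=\{|\sigma-\delta|\le\eta_0\}$. It is holomorphic there apart from a simple pole at $s=\delta$, with residue $\chi^{-1}h_0\int e^{\delta v}\,d\nu$. For $s\in S$ with $|s-\delta|\ge\eta_0$ we have $\|F_s\|_{\Lip(J)}\ll|s|^3$.
\end{proposition}

\begin{proof}
By Theorem \ref{rpf}, the series converges for $\sigma>\delta$ and equals $(I-\Lop_s)^{-1}e^{sv}$. By Theorem \ref{ow}(2), it also converges for $|\sigma-\delta|\le\varepsilon_0$ and $|t|>1$, and there its norm is $O(|s|^3)$. It remains to treat a neighbourhood of the segment $\{\delta+it:|t|\le2\}$.

Near $s=\delta$, analytic perturbation of the simple eigenvalue $1$ gives
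\[
(I-\Lop_s)^{-1}h=\frac{h_0\int h\,d\nu}{\chi\,(s-\delta)}+\text{a holomorphic function of }s.
\]
Now let $t\ne0$. We claim that $I-\Lop_{\delta+it}$ is invertible. If not, Theorem \ref{rpf}(1) provides $u\ne0$ with $\Lop_{\delta+it}u=u$. Then $|u|\le\Lop_\delta|u|$, and the two sides have the same integral against the fully supported measure $\nu$. So they are equal, and $|u|$ is a positive multiple of $h_0$. Equality in the triangle inequality now forces
\[
|f'(y)|^{-it}\frac{u(y)}{|u(y)|}=\frac{u(f(y))}{|u(f(y))|}\qquad\text{for all }y\in J.
\]
Hence the moduli of the multipliers of all periodic orbits in $J$ lie in the geometric progression $e^{2\pi\mathbb Z/t}$. This contradicts Theorem \ref{ow}(1). Since invertibility is an open condition and the segment is compact, the proposition follows.
\end{proof}

\section{Local spectral estimates}

In this section $\Omega$ is an arbitrary bounded open subset of $\C$. Implied constants are absolute unless we say otherwise.

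\subsection{The spectral function}
Let $H_\Omega$ be the Dirichlet Laplacian, with form domain $H^1_0(\Omega)$, and let $u_j$ be real orthonormal eigenfunctions with eigenvalues $k_j^2$. For $x\in\Omega$ and $k>0$, put
\[
E_\Omega(x,k)=\sum_{k_j\le k}u_j(x)^2,\qquad D_\Omega(x,k)=\frac{k^2}{4\pi}-E_\Omega(x,k).
\]
The quantity that we want to estimate is
\[
D_\Omega(k):=\int_\Omega D_\Omega(x,k)\,dx=\frac{|\Omega|}{4\pi}k^2-N_\Omega(k^2).
\]
For an even Schwartz function $g$, let $K_g^\Omega(x)=\sum_jg(k_j)u_j(x)^2$ be the diagonal value of the kernel of $g(\sqrt{H_\Omega})$. For the whole plane this value is $K_g^\C=\frac1{2\pi}\int_0^\infty g(k)k\,dk$. Integration by parts gives
\begin{equation}\label{parts}
K_g^\Omega(x)-K_g^\C=\int_0^\infty D_\Omega(x,k)g'(k)\,dk.
\end{equation}

We use two classical facts. The first is that the Dirichlet heat kernel is dominated by the free one \cite{Da}:
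\begin{equation}\label{heat}
0\le p_\Omega(\tau,x,y)\le p(\tau,x,y)=\frac1{4\pi\tau}e^{-|x-y|^2/4\tau}.
\end{equation}
Taking $\tau=k^{-2}$ and $y=x$ gives
\begin{equation}\label{apriori}
E_\Omega(x,k)\ll k^2.
\end{equation}
In particular, the kernel of $g(\sqrt{H_\Omega})$ is continuous on $\Omega\times\Omega$.

The second fact is that $\cos(\tau\sqrt{H_\Omega})$ propagates supports at speed at most one, with no assumption on the boundary \cite{CGT,Si}. So if two open sets agree in $B(x,T)$, their Dirichlet wave equations have the same solutions for data supported close to $x$, up to any time less than $T$. As $g(\sqrt{H})=\frac1{2\pi}\int\hat g(\tau)\cos(\tau\sqrt H)\,d\tau$, we obtain
\begin{equation}\label{local}
K_g^{\Omega_1}(x)=K_g^{\Omega_2}(x)\quad\text{if }\ \Omega_1\cap B(x,T)=\Omega_2\cap B(x,T)\ \text{ and }\ \operatorname{supp}\hat g\subset(-T,T).
\end{equation}
Here $\Omega_2=\C$ is allowed. We fix an even Schwartz function $\varrho\ge0$ with $\int\varrho=1$ and $\operatorname{supp}\hat\varrho\subset(-1,1)$, and write $\varrho_T(y)=T\varrho(Ty)$.

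The next lemma is well known; see \cite{Sa}. We include the short proof.

\begin{lemma}\label{interior}
For all $x\in\Omega$ and $k>0$ we have $|D_\Omega(x,k)|\ll\min\{k^2,\,k/d(x)\}$.
\end{lemma}

\begin{proof}
Put $T=d(x)$. By \eqref{apriori} we may assume that $kT\ge1$. Let $m(y)=\int_{|y|}^\infty\varrho$. This function is positive and decreases in $|y|$, so $m\le M:=C\,m*\varrho$ for a suitable constant $C$. The function $M$ is even and Schwartz, and $\operatorname{supp}\hat M\subset(-1,1)$. Put
\[
g_0=\mathbf 1_{[-k,k]}*\varrho_T,\qquad g_1(y)=M(T(y-k))+M(T(y+k)).
\]
Then $g_0-g_1\le\mathbf 1_{[-k,k]}\le g_0+g_1$, and \eqref{local} gives $K^\Omega_{g_0\pm g_1}(x)=K^\C_{g_0\pm g_1}$. Therefore both $E_\Omega(x,k)$ and $k^2/4\pi$ lie between $K^\C_{g_0-g_1}$ and $K^\C_{g_0+g_1}$. They differ by at most $2K^\C_{g_1}\ll k/T+1/T^2\ll k/T$.
\end{proof}

We can now show that $D_\Omega(k)$ cannot increase quickly on the scale $k^\delta$. The point is to use monotonicity only near the boundary, and Lemma \ref{interior} elsewhere.

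\begin{lemma}\label{onesided}
Suppose that $\Omega$ satisfies \eqref{volume} with $1<\delta<2$. Then $|D_\Omega(k)|\ll\min\{k^2,k^\delta\}$, and there is $C>0$ such that
\[
D_\Omega(k')-D_\Omega(k)\le C\ell^{\delta-1}k^\delta\qquad\text{whenever }0<\ell\le1\text{ and }k\le k'\le e^\ell k.
\]
The constants depend on $\Omega$ and $\delta$.
\end{lemma}

\begin{proof}
Since $\delta>1$, summing \eqref{volume} over dyadic values of $d(x)$ gives
\begin{equation}\label{dyadic}
\int_\Omega\min\{1/r,\,1/d(x)\}\,dx\ll r^{1-\delta}\qquad\text{for all }r>0.
\end{equation}
The first claim follows from Lemma \ref{interior}, taking $r=1/k$ for the bound $k^\delta$. For the second, $E_\Omega(x,\cdot)$ is non-decreasing, so $D_\Omega(x,k')-D_\Omega(x,k)\le(k'^2-k^2)/4\pi\ll\ell k^2$. By Lemma \ref{interior}, the same difference is $O(k/d(x))$. It is therefore at most $Ck\min\{\ell k,1/d(x)\}$, and we apply \eqref{dyadic} with $r=1/(\ell k)$.
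\end{proof}

\subsection{Conformal changes of variable}
Throughout this subsection, $\Omega_1$ and $\Omega_2$ are bounded open sets, $x\in\Omega_1$, and $\phi$ is a univalent map on $B=B(x,r_0)$ such that
\begin{equation}\label{setting}
\phi(B\cap\Omega_1)=\phi(B)\cap\Omega_2.
\end{equation}
We put
\[
G(k)=|\phi'(x)|^2D_{\Omega_2}\!\left(\phi(x),\frac{k}{|\phi'(x)|}\right)-D_{\Omega_1}(x,k).
\]
This would vanish if $\phi$ were a similarity taking $\Omega_1$ onto $\Omega_2$. In general it is small after smoothing.

\begin{lemma}\label{stable}
Let $g$ be smooth, even, constant on $[-1,1]$ and zero outside $[-2,2]$. Then, for all $k>0$,
\[
\int_0^\infty G(ky)g'(y)\,dy\ll\|g\|_{C^2}\,k^2(kr_0)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Replace $\Omega_1$ by $k(\Omega_1-x)$ and $\Omega_2$ by $k(\Omega_2-\phi(x))/\phi'(x)$. This reduces us to the case $k=1$, $x=\phi(x)=0$ and $\phi'(0)=1$, with $\phi$ univalent on $B(0,R^2)$, where $R^2$ is the original value of $kr_0$. By \eqref{parts}, we must show that
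\begin{equation}\label{goal}
K_g^{\Omega_2}(0)-K_g^{\Omega_1}(0)\ll\|g\|_{C^2}/R.
\end{equation}
By \eqref{apriori} we may assume that $R$ is large.

We first localise. Let $V=\Omega_1\cap B(0,R)$. Then $V$ agrees with $\Omega_1$ in $B(0,R/4)$. By \eqref{setting} and Koebe's quarter theorem, $\phi(V)$ agrees with $\Omega_2$ in the same disc. The function $\tilde g=g*\varrho_{R/4}$ satisfies
\[
|g(y)-\tilde g(y)|\ll\|g\|_{C^1}R^{-1}(1+|y|)^{-3}.
\]
So, by \eqref{apriori}, replacing $g$ by $\tilde g$ changes $K_g(0)$ by $O(\|g\|_{C^1}/R)$ for each of the four open sets. Applying \eqref{local} to $\tilde g$, we see that it suffices to prove \eqref{goal} with $V$ and $\phi(V)$ in place of $\Omega_1$ and $\Omega_2$.

Put $w=|\phi'|$ and $H=H_V$. By Koebe's distortion theorem, $|w-1|\ll1/R$ on $V$. The map $Uu=w\cdot(u\circ\phi)$ is unitary from $L^2(\phi(V))$ to $L^2(V)$. Since $\Delta(u\circ\phi)=w^2(\Delta u)\circ\phi$ and composition with $\phi$ preserves $H^1_0$, we have
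\[
U(1+H_{\phi(V)})^{-1}U^{-1}=w(w^2+H)^{-1}w=:A_w.
\]
Similarly $(1+H)^{-1}=A_1$. Both operators are self-adjoint with spectrum in $[0,1]$. By \eqref{heat} we have $\|e^{-\tau H}\|_{L^2\to L^\infty}\ll\tau^{-1/2}$, so $A_1=\int_0^\infty e^{-\tau}e^{-\tau H}d\tau$ maps $L^2$ to $L^\infty$ with norm $O(1)$. The identity
\[
(w^2+H)^{-1}=A_1+A_1(1-w^2)(w^2+H)^{-1}
\]
then shows that
\begin{equation}\label{close}
\|A_w-A_1\|_{L^2\to L^2}+\|A_w-A_1\|_{L^2\to L^\infty}\ll1/R.
\end{equation}
By interior regularity, $A_wu$ is continuous in $V$ for every $u\in L^2(V)$. Let $b_w\in L^2(V)$ represent the functional $u\mapsto(A_wu)(0)$, and define $b_1$ in the same way. Then $\|b_1\|\ll1$ and $\|b_w-b_1\|\ll1/R$.

For $0<\beta\le1$ set $\Theta(\beta)=\beta^{-2}g\big(\sqrt{\beta^{-1}-1}\big)$. Expanding $b_w$ and $b_1$ in eigenfunctions of $A_w$ and $A_1$, and using $w(0)=1$, we find
\[
K_g^{\phi(V)}(0)=\langle\Theta(A_w)b_w,b_w\rangle,\qquad K_g^V(0)=\langle\Theta(A_1)b_1,b_1\rangle.
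\]
The function $\Theta$ vanishes for $\beta\le1/5$ and equals $g(0)\beta^{-2}$ for $\beta\ge1/2$. It therefore extends to a smooth function supported in $[0,2]$ with $\|\Theta\|_{C^2}\ll\|g\|_{C^2}$. Since $\|e^{i\xi A_w}-e^{i\xi A_1}\|\le|\xi|\,\|A_w-A_1\|$, Fourier inversion and \eqref{close} give
\[
\|\Theta(A_w)-\Theta(A_1)\|\ll R^{-1}\int|\xi\hat\Theta(\xi)|\,d\xi\ll\|g\|_{C^2}/R,
\]
where the last step uses the Cauchy--Schwarz inequality and Plancherel's theorem. Together with the bounds on $b_1$ and $b_w-b_1$, this proves \eqref{goal}.
\end{proof}

We define the \emph{local zeta function} of a bounded open set by
\[
Z_\Omega(x,s)=\int_0^\infty D_\Omega(x,k)k^{-s-1}\,dk,\qquad1<\sigma<2.
\]
By Lemma \ref{interior}, the integral converges absolutely and is holomorphic in $s$. Uniformly for $\sigma$ in compact subsets of $(1,2)$, it satisfies
\begin{equation}\label{zbound}
|Z_\Omega(x,s)|\ll d(x)^{\sigma-2}.
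\end{equation}
The next result shows that $Z_\Omega$ is conformally covariant up to an error smaller than this by a power of $d(x)$.

\begin{proposition}\label{cov}
Assume \eqref{setting} and suppose that $d:=d_{\Omega_1}(x)\le r_0$. Let $0<\theta\le1/6$ and $1+2\theta\le\sigma\le2-2\theta$. Then
\[
|\phi'(x)|^{2-s}Z_{\Omega_2}(\phi(x),s)-Z_{\Omega_1}(x,s)\ll|s|\,d^{\,\sigma-2+\theta},
\]
with an implied constant depending only on $\theta$ and $r_0$.
\end{proposition}

\begin{proof}
The left-hand side equals $\int_0^\infty G(k)k^{-s-1}dk$. Koebe's quarter theorem gives $d_{\Omega_2}(\phi(x))\ge|\phi'(x)|d/4$, so $G(k)\ll\min\{k^2,k/d\}$ by Lemma \ref{interior}. Fix $\omega\in C_c^\infty((1,2))$ with $\int\omega(y)y^{-1}dy=1$. By Fubini's theorem,
\[
\int_0^\infty G(k)k^{-s-1}dk=\int_0^\infty G_s(k)k^{-s-1}dk,\qquad\text{where }\ G_s(k)=\int_0^\infty G(ky)\omega(y)y^{-s-1}dy.
\]
Clearly $G_s(k)\ll\min\{k^2,k/d\}$. We also apply Lemma \ref{stable} to the function $g(r)=\int_{|r|}^\infty\omega(y)y^{-s-1}dy$, which has $\|g\|_{C^2}\ll|s|$, and obtain $G_s(k)\ll|s|k^{3/2}$. The geometric mean of these two bounds, with weights $1-2\theta$ and $2\theta$, gives
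\[
G_s(k)\ll|s|\min\{k^{2-\theta},\,k^{1+\theta}d^{\,2\theta-1}\}.
\]
Integrate against $k^{-\sigma-1}$, using the first bound for $k\le1/d$ and the second for $k>1/d$. Each range contributes $O(|s|d^{\,\sigma-2+\theta})$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We return to $f$, $\Omega$ and $\Phi$ as in Theorem \ref{main}, with $\theta$, $r_0$ and $\eta_0$ as in Section 3. Implied constants may now depend on all of these. We write $\Omega'=\Phi(\Omega)$ and $Z(x,s)=Z_\Omega(x,s)$. Since $\Phi$ is bi-Lipschitz on $\overline\Omega$ and $\partial\Omega'=\Phi(J)$, the set $\Omega'$ also satisfies \eqref{volume}.

\subsection{Continuation of the zeta function and smoothed counts}
For $x\in\Omega$, let $x^*$ be a nearest point of $J$, chosen in a Borel way. For $h\in\Lip(J)$ and $\delta<\sigma<2$, put
\[
\mathcal Z_s(h)=\int_\Omega h(x^*)Z(x,s)\,dx.
\]
This converges by \eqref{integrable} and \eqref{zbound}. Let $\Sigma$ be the strip $|\sigma-\delta|<\theta/2$. It lies within the range allowed in Proposition \ref{cov}, and it contains the strip $S$ of Proposition \ref{resolvent}.

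\begin{lemma}\label{renewal}
There is a holomorphic family $(\mathcal R_s)_{s\in\Sigma}$ of bounded linear functionals on $\Lip(J)$ such that $\|\mathcal R_s\|\ll|s|$ and
\[
\mathcal Z_s(h-\Lop_sh)=\mathcal R_s(h)\qquad\text{for }s\in\Sigma\text{ with }\sigma>\delta.
\]
\end{lemma}

\begin{proof}
Let $W=\{x\in\Omega:d(x)<r_0\}$ and $W'=f^{-1}(W)\subset\Omega$. For $x\in W$, let $\phi$ run over the branches of $f^{-1}$ on $B(x^*,4r_0)$. The change of variable $y=\phi(x)$ on $W'$ gives
\begin{equation}\label{split}
\begin{split}
\mathcal Z_s(h-\Lop_sh)={}&\int_{\Omega\setminus W'}h(y^*)Z(y,s)\,dy-\int_{\Omega\setminus W}(\Lop_sh)(x^*)Z(x,s)\,dx\\
&+\int_W\sum_\phi Q_\phi(x,s)\,dx,
\end{split}
\end{equation}
where
\[
Q_\phi(x,s)=h\big(\phi(x)^*\big)\,|\phi'(x)|^2Z(\phi(x),s)-h\big(\phi(x^*)\big)\,|\phi'(x^*)|^sZ(x,s).
\]
The sets $\Omega\setminus W$ and $\Omega\setminus W'$ lie at a positive distance from $J$. So, by \eqref{zbound}, the first two integrals in \eqref{split} are holomorphic on $\Sigma$ and are $O(\|h\|_\infty)$.

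By Koebe's theorem, $|\phi'|$, $1/|\phi'|$ and $|\phi''|$ are uniformly bounded on $B(x^*,2r_0)$. By complete invariance, $\phi$ satisfies \eqref{setting} with $\Omega_1=\Omega_2=\Omega$. Hence Proposition \ref{cov} gives
\[
|\phi'(x)|^2Z(\phi(x),s)=|\phi'(x)|^sZ(x,s)+O\big(|s|d(x)^{\sigma-2+\theta}\big).
\]
We also have $|\phi'(x)|^s-|\phi'(x^*)|^s\ll|s|d(x)$. Since $\phi(x^*)\in J$,
\[
|\phi(x)^*-\phi(x^*)|\le2|\phi(x)-\phi(x^*)|\ll d(x).
\]
Combining these three estimates with \eqref{zbound}, we obtain
\[
Q_\phi(x,s)\ll|s|\,\|h\|_{\Lip(J)}\,d(x)^{\sigma-2+\theta}.
\]
On $\Sigma$ we have $\sigma+\theta>\delta+\theta/2$. By \eqref{integrable}, the last integral in \eqref{split} therefore converges on all of $\Sigma$, is holomorphic there, and is $O(|s|\,\|h\|_{\Lip(J)})$. We define $\mathcal R_s(h)$ to be the right-hand side of \eqref{split}.
\end{proof}

Now set
\begin{equation}\label{constant}
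c=\chi^{-1}\mathcal R_\delta(h_0),\qquad A=c\,\Hd(\Phi(J)).
\end{equation}
The constant $c$ does not depend on $\Phi$. For $\delta<\sigma<2$, consider the absolutely convergent integral
\[
Y(s)=\int_0^\infty D_{\Omega'}(k)k^{-s-1}dk=\int_{\Omega'}Z_{\Omega'}(y,s)\,dy.
\]

\begin{proposition}\label{continuation}
The function $Y$ extends meromorphically to a neighbourhood of $S$. Its only possible pole there is a simple pole at $s=\delta$, with residue $A$. For $s\in S$ with $|s-\delta|\ge\eta_0$ we have $Y(s)\ll|s|^4$.
\end{proposition}

\begin{proof}
Choose a real $v\in C^1_c(\C)$ which equals $\log|\Phi'|$ near $J$. Choose $r_1>0$ such that $\Phi$ is defined on $B(x,r_1)$ for all $x\in\overline\Omega$. Then $\Phi$ satisfies \eqref{setting} on these discs, with $\Omega_1=\Omega$ and $\Omega_2=\Omega'$. Substituting $y=\Phi(x)$, we get
\[
Y(s)-\mathcal Z_s(e^{sv})=\int_\Omega\Big(|\Phi'(x)|^2Z_{\Omega'}(\Phi(x),s)-|\Phi'(x^*)|^sZ(x,s)\Big)\,dx.
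\]
Where $d(x)\le r_1$, the integrand is $O(|s|d(x)^{\sigma-2+\theta})$, by Proposition \ref{cov} and \eqref{zbound} as in the last proof. Elsewhere it is bounded, by \eqref{zbound}. So the difference extends holomorphically to $\Sigma$ and is $O(|s|)$ there.

For $\sigma>\delta$ we have $e^{sv}=F_s-\Lop_sF_s$, so Lemma \ref{renewal} gives
\[
\mathcal Z_s(e^{sv})=\mathcal R_s(F_s).
\]
The continuation and the bound now follow from Proposition \ref{resolvent}. The residue at $\delta$ is
\[
\chi^{-1}\mathcal R_\delta(h_0)\int_J|\Phi'|^\delta\,d\Hd=c\,\Hd(\Phi(J)).\qedhere
\]
\end{proof}

Next we introduce the shrinking windows. Fix a smooth function $\psi\ge0$ supported in $[0,1]$ with $\int\psi=1$, and let $\Psi(z)=\int\psi(y)e^{zy}dy$. For $0<\ell\le1$, define
\begin{equation}\label{smoothed}
D^\pm_\ell(k)=\int_0^1D_{\Omega'}(ke^{\pm\ell y})\psi(y)\,dy.
\end{equation}

\begin{proposition}\label{aux}
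Uniformly for $k\ge1$ and $0<\ell\le1$,
\[
D^\pm_\ell(k)=Ak^\delta+O\big(\ell k^\delta+\ell^{-6}k^{\delta-\eta_0}\big).
\]
\end{proposition}

\begin{proof}
The function $D_\ell^\pm$ is continuous, and
\[
\int_0^\infty D^\pm_\ell(k)k^{-s-1}dk=Y(s)\Psi(\pm\ell s)\qquad\text{for }\delta<\sigma<2.
\]
Six integrations by parts show that $\Psi(\pm\ell s)\ll(\ell|s|)^{-6}$ on $S$. Fourier inversion in the variable $\log k$ therefore gives
\[
D^\pm_\ell(k)=\frac1{2\pi i}\int_{\sigma=\delta+\eta_0}Y(s)\Psi(\pm\ell s)k^s\,ds.
\]
By Proposition \ref{continuation}, we may move the line of integration to $\sigma=\delta-\eta_0$. The pole contributes $A\Psi(\pm\ell\delta)k^\delta=Ak^\delta+O(\ell k^\delta)$. On the new line the integrand is $O(\ell^{-6}|s|^{-2}k^{\delta-\eta_0})$, which gives the other error term.
\end{proof}

\subsection{Removing the smoothing}
Applying Lemma \ref{onesided} to $\Omega'$ and averaging against $\psi$, we obtain
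\begin{equation}\label{sandwich}
D^+_\ell(k)-C\ell^{\delta-1}k^\delta\le D_{\Omega'}(k)\le D^-_\ell(k)+C\ell^{\delta-1}k^\delta.
\end{equation}
Proposition \ref{aux} now gives
\[
D_{\Omega'}(k)=Ak^\delta+O\big(\ell^{\delta-1}k^\delta+\ell^{-6}k^{\delta-\eta_0}\big).
\]
We take $\ell=k^{-\eta_0/7}$ and $\lambda=k^2$. This proves \eqref{mainformula} with $\eta=\eta_0(\delta-1)/14$ and with $c$ as in \eqref{constant}.

It remains to show that $c>0$. For this we take $\Phi$ to be the identity and use the heat trace. For any bounded open set,
\begin{equation}\label{deficit}
\mathcal W(\tau):=\frac{|\Omega|}{4\pi\tau}-\sum_je^{-\tau k_j^2}=\int_0^\infty2\tau k\,e^{-\tau k^2}D_\Omega(k)\,dk.
\end{equation}
If $k^{-\delta}D_\Omega(k)$ is bounded and tends to $A$, dominated convergence gives
\begin{equation}\label{abel}
\lim_{\tau\to0^+}\tau^{\delta/2}\mathcal W(\tau)=A\,\Gamma(1+\delta/2).
\end{equation}
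In our case this holds with $A=c\,\Hd(J)$. On the other hand, by the semigroup property and \eqref{heat},
\[
\sum_je^{-\tau k_j^2}=\int_\Omega\int_\Omega p_\Omega(\tau/2,x,y)^2\,dy\,dx\le\int_\Omega\int_\Omega p(\tau/2,x,y)^2\,dy\,dx.
\]
Since $\int_\C p(\tau/2,x,y)^2dy=1/(4\pi\tau)$, it follows that
\[
\mathcal W(\tau)\ge\int_\Omega\int_{\C\setminus\Omega}p(\tau/2,x,y)^2\,dy\,dx.
\]
Let $\tau$ be small. By \eqref{regular}, there are $\gg\tau^{-\delta/2}$ disjoint discs of radius $\sqrt\tau$ centred on $J$. By Lemma \ref{discs}, each of them meets both $\Omega$ and $\C\setminus\Omega$ in a set of area $\gg\tau$. For $x$ and $y$ in the same disc we have $p(\tau/2,x,y)\gg1/\tau$. So each disc contributes $\gg1$ to the double integral, and $\mathcal W(\tau)\gg\tau^{-\delta/2}$. By \eqref{abel}, $c>0$. This completes the proof of Theorem \ref{main}.

\subsection{Proof of Theorem \ref{tauber}}
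Let $\Omega$ now be any bounded open set satisfying \eqref{volume} with $1<\delta<2$. By Lemma \ref{onesided}, the function $X(y)=e^{-\delta y}D_\Omega(e^y)$ is bounded on $\R$. One implication is therefore \eqref{abel}.

For the converse, put $\tau=e^{-2b}$. Then \eqref{deficit} becomes
\[
\tau^{\delta/2}\mathcal W(\tau)=\int_\R X(b+y)\,q(y)\,dy,\qquad q(y)=2e^{(2+\delta)y}\exp(-e^{2y}).
\]
We have $\int q(y)e^{i\xi y}dy=\Gamma(1+(\delta+i\xi)/2)$, which never vanishes. By hypothesis, the integral above tends to $A\int q$ as $b\to\infty$. Wiener's Tauberian theorem \cite[Chapter II]{Ko} then shows that $\int X(b+y)q_1(y)\,dy\to A\int q_1$ for every $q_1\in L^1(\R)$.

Define $D^\pm_\ell$ by \eqref{smoothed} with $\Omega$ in place of $\Omega'$. For each fixed $\ell$, we conclude that $k^{-\delta}D^\pm_\ell(k)\to A\Psi(\pm\ell\delta)$ as $k\to\infty$. The inequalities \eqref{sandwich} used only Lemma \ref{onesided}, so they hold for $\Omega$. Letting first $k\to\infty$ and then $\ell\to0$ in them gives $k^{-\delta}D_\Omega(k)\to A$, as required. \qed

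\end{document}
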